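\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}}
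\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Cor}{\mathrm{C}}
\newcommand{\adm}{\mathrm{adm}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Eis}{Eis}

\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cly}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\title[Motivic $\pi_1$ of CM elliptic curves and homology of $\GL_k$]{Motivic fundamental groups of CM elliptic curves\\ and homology of $\GL_k$ over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve with complex multiplication by an order in an imaginary quadratic field $K$. For the Gaussian and Eisenstein curves at prime level, N.~Malkin mapped the chain complex of a Bianchi threefold onto the depth-2 part of the cochain complex of the elliptic Galois Lie algebra.

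We treat every $K$ and every depth, and we find all the relations in the limit over all levels. When all torsion points are removed, the depth-$k$ part of the cochain complex is \emph{isomorphic} to an explicit modular complex for $\GL_k(K)$. The Galois Lie algebra is then free on generators dual to the Beilinson--Levin classes, and its depth filtration is its lower central series. The results are unconditional: we work with systems of Hodge realizations at all embeddings of $\ol\QQ$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We determine the action of the motivic Galois Lie algebra on the fundamental group of a CM elliptic curve with all its torsion points removed. The answer extends the connection with Bianchi threefolds found by A.~Goncharov \cite{G2} and N.~Malkin \cite{M}.

\subsubsection*{Motivation}
Let $K\subset\CC$ be an imaginary quadratic field and $E=\CC/L_0$, where $L_0\subset K$ is a lattice. For a finite subgroup $S\subset E$, the motivic Galois Lie algebra acts by outer derivations on the Lie algebra of the unipotent fundamental group of $E-S$. Denote the image by $\fg_S$. It is filtered by \emph{depth}; this filtration comes from the lower central series of the kernel of $\pi_1(E-S)\to\pi_1(E)$. Put
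\[\fg_E=\varprojlim_S\fg_S,\]
and let $\Lie^\vee(E)$ be the dual Lie coalgebra. Its depth-1 part is spanned by the values of the elliptic polylogarithm \cite{BL} at torsion points. The problem is to describe the higher depths, that is, the standard cochain complex $\CE^\bullet(\gr^D\Lie^\vee(E))$.

\subsubsection*{Bianchi threefolds}
The main theorem of \cite{M} concerns $L_0=\ZZ[i]$ or $\ZZ[e^{2\pi i/3}]$ and a prime level. It sends the ideal triangles of the Bianchi tessellation to elements of depth 2, and the geodesics to wedge products of Beilinson--Levin classes. The result is a surjective morphism of complexes. In depth $k$, the same paper gives a surjection from a relaxed modular complex, defined by the first shuffle and dihedral relations. The kernels of these maps are not determined there.

\subsubsection*{The main construction}
Let $V=K^k$. A \emph{symbol} is a linear combination of words $[l_1|\cdots|l_k]$ in linearly independent forms on $V$, taken up to scalars, which satisfies the integrability condition for iterated integrals of the forms $d\log l_i$. We give symbols coefficients in the Schwartz functions on $V\otimes_K\Af$. We require the coefficient of $[l_1|\cdots|l_k]$ to vanish on the hyperplanes $l_i=0$. Modulo shuffle products, these elements form a $\GL(V)$-module $\MM(V)$. Deconcatenation makes it the first term of a complex $\MM^\bullet(V)$ in degrees $1,\dots,k$, which we call the \emph{adelic modular complex}.

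For $k=2$, symbols modulo shuffles are ideal triangles in $\HH^3$ with vertices in $\PP^1(K)$, modulo boundaries of ideal tetrahedra. The differential takes a triangle to its three sides.

Let $T(V)$ be the space of polynomial functions on $V\otimes_\QQ\RR$. Our main results are proved in \S\ref{sec:relating}.

\begin{thmA}
For every imaginary quadratic field $K$ and every $k\geq1$, there is an isomorphism of complexes
\[\theta:\bigl(\MM^\bullet(V)\otimes T(V)\bigr)_{\GL(V)}\xrightarrow{\ \sim\ }\CE^\bullet\bigl(\gr^D\Lie^\vee(E)\bigr)_{D=k}.\]
For $k\geq2$ both complexes are acyclic.
\end{thmA}

Let $\fX_{a,b}$ be the set of algebraic Hecke characters $\chi:\Af^\times\to\CC^\times$ with $\chi(c)=c^a\ol c^{\,b}$ for $c\in K^\times$.

\begin{thmB}
The Lie algebra $\fg_E$ is free pronilpotent, and its depth filtration is its lower central series. It has one generator of Hodge type $(-a-1,-b-1)$ for each nontrivial $\chi\in\fX_{a,b}$ with $a,b\geq0$, and one generator of type $(-1,-1)$ for each prime of $K$.
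\end{thmB}

The proof has a geometric half and a homological half. In the first, we let the Galois Lie algebra act on complements of torsion divisors in $E^k$. The group $\GL_k(K)$ acts on this tower of varieties, and this produces the relations. In the second, we prove a vanishing theorem for the homology of $\GL_k(K)$ with coefficients in an adelic Steinberg module (Theorem~\ref{thm:vanishing}). It shows that there is no room for further relations.

Theorem~B also has a consequence at finite level: for class number one, each $\fg_{E[\mathfrak a]}$ is generated by lifts of its depth-1 part (Corollary~\ref{cly:finite}). We do not determine the relations in $\fg_S$ for a fixed $S$.

\subsubsection*{Hodge realization}
By a motive we mean a system of Hodge realizations at all embeddings of $\ol\QQ$. If only one embedding is retained, as in \cite{M}, then $\theta$ remains a surjective morphism of complexes. It is an isomorphism in all depths exactly when the depth-1 classes stay linearly independent at that embedding. This is a question on special values which we do not address.

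Our depth filtration is the one described in the introduction of \cite{M}. We do not pass to a symmetric quotient, and we remove the base point by a division instead of an average. No result of \cite{M} is used in the proofs.

The following earlier work is closest to ours.
\begin{enumerate}
\item \emph{Modular complexes.} They were introduced by Goncharov \cite{G1,G3} for $\mathbb G_m-\mu_N$. In that setting the Galois Lie algebra is free for $N=1,2,3,4,6,8$ \cite{Br,D2}; the proofs take their upper bound from the $K$-theory of number fields. For once-punctured CM curves, S.~Ishii \cite{I} proved a generation statement under a hypothesis on Galois cohomology. Our upper bound comes from the relations themselves.
\item \emph{Steinberg modules.} Symbols modulo shuffles form the stable Steinberg module studied in \cite{CRR,KRS}, and Lemma~\ref{lma:expansion} is a form of the decomposition of correlators given there. Lemma~\ref{lma:resolutions} adapts the Koszul property of the Steinberg modules \cite{MNP}. Related restricted Steinberg modules appear in \cite{X}.
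\item \emph{Eisenstein cocycles.} The action of $\GL_2$ on the square of a curve was used to construct cocycles with values in $K_2$ in \cite{SV}, and for all imaginary quadratic fields in \cite{LSSW}.
\end{enumerate}

\subsubsection*{Structure}
In \S\ref{sec:fundamental} we set up the Galois action and the depth filtration. In \S\ref{sec:correlators} we construct the correlators and compute their coproduct. In \S\ref{sec:modular} we compute the coinvariants of the modular complex and prove Theorems A and B. In \S\ref{sec:applications} we return to the Bianchi complexes and to finite level.

\section{Fundamental Lie algebras}
\label{sec:fundamental}

\subsection{Notation}
The letters $V,W$ denote finite-dimensional $K$-vector spaces; their subspaces and hyperplanes are always defined over $K$. Lie algebras and homology have complex coefficients. Let $\Af$ be the finite adeles of $K$. Put
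\[V_f=V\otimes_K\Af,\qquad V_\RR=V\otimes_\QQ\RR,\qquad V_\CC=V\otimes_\QQ\CC,\qquad R(V)=\Sym V_\CC.\]
The graded dual of $R(V)$ is $T(V)=\bigoplus T_{a,b}(V)$. Here $T_{a,b}$ consists of the polynomials on $V_\RR$ of holomorphic degree $a$ and antiholomorphic degree $b$.

Let $\SSS(V)$ be the space of locally constant compactly supported functions on $V_f$, and $\SSS^0(V)$ the subspace of functions vanishing at $0$. Elements of $\SSS(V)$ invariant under a $\ZZ$-lattice $L\subset V$ are the same as finitely supported functions on $V/L$. Groups act on functions by $(g\phi)(v)=\phi(g^{-1}v)$.

Let $\RRR$ be the Tannakian category of Hodge realizations over $\ol\QQ\subset\CC$ (\cite[\S1]{D1}, \cite[\S2]{DG}). An object is a vector space over $\ol\QQ$ with weight and Hodge filtrations, together with a rational structure at each complex embedding that makes it a mixed Hodge structure. Use the Betti fiber functor at the given embedding. Take the subgroup of the Tannaka group acting trivially on $\gr^W$, and let $\fg$ be $\gr^W$ of its Lie algebra, tensored with $\CC$. It acts on $\gr^W$ of every object and is graded by Hodge type. We say \emph{type $(p,q)$} for Hodge type $(-p,-q)$. Elements $\sigma\in\fg$ are always taken homogeneous.

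\subsection{Complements of torsion divisors}
For a lattice $L\subset V$, the torus $V_\RR/L$ is an abelian variety over $\ol\QQ$, isogenous to a power of $E$. A $K$-linear map respecting lattices induces a homomorphism. A \emph{torsion divisor} $Y$ is the image of $v+H_\RR$, where $v\in V$ and $H=H_Y$ is a hyperplane. The letter $U$ will denote the complement of finitely many torsion divisors in some $V_\RR/L$. We \emph{shrink} $U$ by passing to a sublattice and removing more divisors.

Fix a nonzero algebraic tangent vector $v_0$ at $0\in E$. Then each $u\in V$ gives an algebraic vector field on $V_\RR/L$. A \emph{base point} of $U$ is a pair $(x,u)$, where $x$ is a torsion point and $u$ is transversal to the removed divisors through $x$. If $x\in U$, it is the ordinary base point $x$. Otherwise it is tangential.

Let $\fp(U)$ be $\gr^W$ of the Lie algebra of the unipotent fundamental group, tensored with $\CC$. It does not depend on the base point. We use the following standard properties of fundamental groupoids (\cite[\S\S10--15]{D1}, \cite{HZ}; see also \cite{T} for tangential base points in higher dimension).
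\begin{enumerate}
\item[(P1)] A base point $b$ gives an action $\sigma\mapsto\sigma_b$ of $\fg$ on $\fp(U)$ by derivations. The path torsors give elements $c_\sigma(b,b')\in\fp(U)$ of the same type as $\sigma$, with
\[\sigma_{b'}-\sigma_b=\ad c_\sigma(b,b'),\qquad c_\sigma(b,b'')=c_\sigma(b,b')+c_\sigma(b',b'').\]
These data are functorial.
\item[(P2)] The Lie algebra $\fp(U)$ is generated by its weight $-1$ part $V_\CC$ and by the meridians $e_Y$, which have type $(1,1)$. The $e_Y$ generate the kernel of $\fp(U)\to V_\CC$ as an ideal. At a puncture $x$ of a curve, $\sigma_{(x,u)}e_x=0$. Moreover $c_\sigma((x,u),(x,\alpha u))=\pm\kappa_\alpha(\sigma)e_x$, where $\kappa_\alpha$ is the Kummer class of $\alpha$.
\item[(P3)] Let $Z$ be an abelian subvariety of $V_\RR/L$. Remove from $Z$ the divisors that do not contain it, obtaining $Z^\circ$. Remove from its normal space the hyperplanes tangent to the divisors that do contain it, obtaining $N_Z^\circ$. Specialization to the normal bundle is a morphism in $\RRR$ from the fundamental groupoid of $Z^\circ\times N_Z^\circ$ to that of $U$, with tangential base points on the target. These morphisms are transitive for nested $Z$.
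\end{enumerate}
The base points of $U$ that come from ordinary or tangential base points of $N^\circ_{\{0\}}$ will be called \emph{local}. They include the $(0,u)$. By (P3),
\begin{equation}
\text{for local $b,b'$, the element $c_\sigma(b,b')$ is a Lie polynomial in the $e_Y$ with $0\in Y$.}
\label{eqn:local}
\end{equation}

\subsection{The depth filtration}
Put $D^0=\fp(U)$, $D^1=\ker(\fp(U)\to V_\CC)$ and $D^{n+1}=[D^1,D^n]$ for $n\geq1$. Since $[V_\CC,V_\CC]\subset D^1$, the adjoint action makes each $\gr^n=D^n/D^{n+1}$ an $R(V)$-module.

\begin{lma}
\label{lma:gr}
We have $\gr^1\fp(U)=\bigoplus_YR(V/H_Y)e_Y$. If $U$ is an affine curve, then $\bigoplus_{n\geq1}\gr^n$ is the free Lie algebra on $\gr^1$. In that case each nonzero $h\in V_\CC$ acts injectively on $\gr^n\subset(\gr^1)^{\otimes n}$ for $n\geq1$.
\end{lma}
\begin{proof}
For an affine curve, the only relation in $\fp(U)$ is $[h,h']=\sum e_Y$, for a suitable basis $h,h'$ of $V_\CC$. So $\fp(U)$ is free. By Lazard elimination, $D^1$ is free on the elements $(\ad h)^i(\ad h')^je_Y$.

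In general, a meridian commutes with loops running along its divisor, so $(H_Y)_\CC$ kills $e_Y$. Hence the displayed sum maps onto $\gr^1$. The projections to the curves attached to the lines $V/H$ show that this map is injective.
\end{proof}

Write $\fp_S=\fp(E-S)$ and $b_s=(s,1)$ for $s\in S$. We define $\fg_S$ as the image of $\sigma\mapsto\sigma_{b_0}$ modulo $\CC\ad e_0$. By (P2) it does not depend on $v_0$. Let $D^k\fg_S$ consist of the classes that contain a derivation with values in $D^k\fp_S$. Put $D^k\fg_E=\varprojlim D^k\fg_S$, and let $D^k\fg$ be its preimage under the surjection $\fg\to\fg_E$. By weights, $D^1\fg=\fg$. The space $\gr^D_k\Lie^\vee(E)$ is the continuous graded dual of $D^k\fg/D^{k+1}\fg$.

\begin{lma}
\label{lma:depth}
Let $\sigma\in D^k\fg$ have type $(p,q)$.
\begin{enumerate}[(a)]
\item If $\min(p,q)<k$, then $\sigma$ maps to zero in $\fg_E$.
\item Suppose that $k=1$ or $(p,q)\neq(1,1)$. Then for every $U$ and all base points $b,b'$,
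\[c_\sigma(b,b')\in D^k\fp(U),\qquad\sigma_b(D^n\fp(U))\subset D^{n+k}\fp(U)\quad(n\geq0).\]
\end{enumerate}
\end{lma}
\begin{proof}
First, $c_\sigma(b,b')\in D^1$ always. Indeed, multiplication by a suitable $N$ sends both base points to $0$, and it multiplies the image of $c_\sigma(b,b')$ in $V_\CC$ by $N$.

Consider $E-S$. Choose $\beta\in\CC$ such that $\sigma'=\sigma_{b_0}-\beta\ad e_0$ has values in $D^k$. In case (b) we may take $\beta=0$. By translation, $\sigma_{b_s}-\beta\ad e_s$ also has values in $D^k$. The difference of these two derivations is $\ad c$, where $c=c_\sigma(b_0,b_s)-\beta(e_s-e_0)$. Lemma~\ref{lma:gr} gives $c\in D^k$. Hence $\sigma'e_s=-[c,e_s]\in D^{k+1}$, and $\sigma'$ raises depth by $k$.

Applying $\sigma'$ to $[h,h']\in D^1$, we get $h\cdot\sigma'(h')=h'\cdot\sigma'(h)$ in $\gr^k$. The module $(\gr^1)^{\otimes k}$ is free over $R(K)$. So $\sigma'(h)=h\cdot B$ for an element $B\in(\gr^1)^{\otimes k}$ of type $(p,q)$. If $\min(p,q)<k$, then $B=0$, and so $\sigma\in D^{k+1}\fg$. Iterating proves (a).

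For (b), consider the intersection of $U$ with a torsion translate of an elliptic subgroup, and suppose it is nonempty. This curve is dominated by some $E-S$, and any two of its base points lift to points $b_s$, up to scaling of tangent vectors. By (P2), scaling is harmless under the hypothesis of (b). So (b) holds on all these curves.

Any two base points of $U$ are joined by a chain of such curves, whence $c_\sigma(b,b')\in D^k$. Through an ordinary base point there is such a curve in every direction, whence $\sigma_b(V_\CC)\subset D^k$. Finally, $\sigma_{b'}e_Y=0$ for a base point $b'$ at a general torsion point of $Y$, whence $\sigma_be_Y\in D^{k+1}$.
\end{proof}

\section{Correlators on powers of a CM elliptic curve}
\label{sec:correlators}

From now on $\dim V=k$ and $G=\GL(V)$.

\subsection{Symbols}
A \emph{frame} is a word $F=[H_1|\cdots|H_k]$ of hyperplanes with zero intersection. We also write $F=[l_1|\cdots|l_k]$, where $H_i=\ker l_i$. The \emph{flats} of $F$ are the intersections of some of the $H_i$.

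The \emph{holonomy algebra} of a finite set of hyperplanes has generators $e_H$ and relations
\[[e_H,t_Z]=0\quad(Z\subset H,\ \operatorname{codim}Z=2),\qquad\text{where }t_Z=\sum_{H'\supset Z}e_{H'}.\]
The same relation then holds for every subspace $Z\subset H$. A finite linear combination $\xi=\sum c_FF$ of frames is a linear form on words in the $e_H$. We call it a \emph{symbol} if it factors through the holonomy algebra of one, hence of any, finite set containing its hyperplanes. This is equivalent to integrability:
\[\sum c_F[l_1|\cdots|d\log l_i\wedge d\log l_{i+1}|\cdots|l_k]=0\qquad(1\leq i<k).\]
Let $\III(V)$ be the space of symbols. Let $\MMM(V)$ be its quotient by the symbols that vanish on Lie polynomials.

Let $x_1,\dots,x_k$ be a basis of $V^*$, put $x_0=0$, and let $t_{ij}$ be the generator attached to the hyperplane $x_i=x_j$. The holonomy algebra of these hyperplanes acts on the free associative algebra on $e_0,\dots,e_k$ through the derivations
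\begin{equation}
t_{ij}:\quad e_i\mapsto[e_i,e_j],\qquad e_j\mapsto[e_j,e_i],\qquad e_l\mapsto0\quad(l\neq i,j).
\label{eqn:artin}
\end{equation}
The \emph{correlator symbol} $\Cor(x_1,\dots,x_k)$ sends a word $w$ in the $t_{ij}$ to the coefficient of $e_0e_1\cdots e_k$ in $w(e_0)$. This coefficient vanishes unless the letters of $w$ form a spanning tree on $\{0,\dots,k\}$. So $\Cor$ is a symbol. From (\ref{eqn:artin}),
\begin{equation}
\Cor(x_1,\dots,x_k)=[x_1|\cdots|x_k]+(\text{frames containing some $x_i-x_j$ with $i,j\geq1$}).
\label{eqn:leading}
\end{equation}
For example, $\Cor(x_1,x_2)=[x_1|x_2]+[x_1-x_2|x_1]-[x_1-x_2|x_2]$.

\begin{lma}
\label{lma:expansion}
Let $\xi=\sum c_F[l_1|\cdots|l_k]$ be a symbol, and let $y\in V$ lie on none of its hyperplanes. Then in $\MMM(V)$,
\[\xi=\sum c_F\,\Cor\Bigl(\frac{l_1}{l_1(y)},\dots,\frac{l_k}{l_k(y)}\Bigr).\]
\end{lma}
\begin{proof}
If $y\in H'$ and $y\notin H$, then $H'$ is the only hyperplane containing both $H\cap H'$ and $y$. The relations therefore show that the Lie subalgebra generated by the $e_H$ with $y\notin H$ is an ideal of the holonomy Lie algebra. By (\ref{eqn:leading}), the two sides agree on this ideal. Both vanish on the subalgebra generated by the $e_{H'}$ with $y\in H'$, because such hyperplanes never form a frame. The two subalgebras together span the Lie algebra.
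\end{proof}

\subsection{Generating series}
A frame $F$ identifies $\SSS(V)$ with $\bigotimes\SSS(V/H_i)$ and $R(V)$ with $\bigotimes R(V/H_i)$. If $U$ is small enough, $\phi\in\SSS(V)$ thus becomes a function of $k$-tuples of removed divisors $Y_i$ parallel to the $H_i$. Define an $R(V)$-linear map $\lambda_{F\otimes\phi}:(\gr^1\fp(U))^{\otimes k}\to R(V)$ by
\[r_1e_{Y_1}\otimes\dots\otimes r_ke_{Y_k}\mapsto\phi(Y_1,\dots,Y_k)\,r_1\otimes\dots\otimes r_k\]
on such tuples, and by zero on all others. It is compatible with shrinking $U$. Extend the definition linearly in $F$.

\begin{lma}
\label{lma:descent}
If $\xi$ is a symbol and $U$ is small enough, the restriction of $\lambda_{\xi\otimes\phi}$ to Lie polynomials factors through $\gr^k\fp(U)$.
\end{lma}
\begin{proof}
By Lemma~\ref{lma:expansion}, linearity, scaling and translation, we may assume that $V=K^k$, $\xi=\Cor(x_1,\dots,x_k)$ and $\phi=\one_{L_0^k}$. The map is then pulled back from the configuration space of points $x_0,\dots,x_k$ on $E$. Let $\ft$ be the Lie algebra of that space. Let $\ft'$ be the Lie algebra for one more point $x_*$.

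We recall their structure from \cite{Be}. The generators are $t_{ij}$ and $h_i$, where $h\in K_\CC$. The $t_{ij}$ satisfy the holonomy relations, and for distinct indices
\[[h_i,t_{jl}]=0,\qquad[h_i+h_j,t_{ij}]=0,\qquad[h_i,h'_j]\in\CC t_{ij}.\]
The kernel $\ff$ of $\ft'\to\ft$ is the Lie algebra of the fiber, a curve with $k+1$ punctures. It is generated by the $h_*$ and the $e_i=t_{*i}$. Give $\ff$ its own depth filtration.

The relations show that $D^n\ft'$ raises depth on $\ff$ by $n$. For $i,j\neq*$, the derivations of $\gr\,\ff$ induced by $h_i$ and $t_{ij}$ kill every $h'_*$. The first acts on $R(K)e_l$ as multiplication by $-\delta_{il}h$. The second is given by (\ref{eqn:artin}).

Let $w$ be a Lie polynomial of degree $k$ in $\gr^1\ft$ that vanishes in $\gr^k\ft$. Write it in terms of the $h_i$ and $t_{ij}$, and let $\widetilde w\in\ft'$ be given by the same expression. Then $\widetilde w\in D^{k+1}\ft'+z$ for some $z\in\ff$, and $z\in D^1\ff$ by weights. We have $[\widetilde w,h_*]\in D^{k+1}\ff$, hence $[z,h_*]\in D^{k+1}\ff$. Lemma~\ref{lma:gr} gives $z\in D^{k+1}\ff$. Therefore $w$ acts by zero on $\gr\,\ff$.

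It remains to recover $\lambda_{\xi\otimes\phi}(w)$ from this action. For any $w\in(\gr^1\ft)^{\otimes k}$, take the component of $w(e_0)$ in $R(K)e_0\otimes\dots\otimes R(K)e_k$. This map intertwines $h_i$, for $i\geq1$, with multiplication by $-h$ in the factor $R(K)e_i$. It vanishes on the summands of $(\gr^1\ft)^{\otimes k}$ that are not indexed by frames. The summand of a frame $F$ is free of rank one over $R(K^k)$, and its generator goes to $c_F\,e_0\cdots e_k$, by the definition of $\Cor$. So this component is $\lambda_{\xi\otimes\phi}(w)$, up to the substitution $h\mapsto-h$.
\end{proof}

Let $\sigma\in D^k\fg$ have type $(p,q)$ with $p,q\geq k$, and let $b$ be a local base point. By Lemma~\ref{lma:depth} and (\ref{eqn:local}), $\sigma_b$ induces a derivation $\ol\sigma$ of $\gr\,\fp(U)$ of degree $k$. It satisfies $h\cdot\ol\sigma(h')=h'\cdot\ol\sigma(h)$ for $h,h'\in V_\CC$. Since $R(V)$ is a polynomial ring in at least two variables, there is a unique $\Theta^b_\sigma(\xi\otimes\phi)\in R(V)$ with
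\begin{equation}
\lambda_{\xi\otimes\phi}(\ol\sigma h)=-h\,\Theta^b_\sigma(\xi\otimes\phi)\qquad(h\in V_\CC).
\label{eqn:Theta}
\end{equation}
This \emph{correlator} has bidegree $(p-k,q-k)$. It is linear in $\xi\in\MMM(V)$ and in $\phi\in\SSS(V)$. For $b=(0,u)$ we write $\Theta^u_\sigma$.

\begin{thm}
\label{thm:correlators}
Let $\sigma$ be as above.
\begin{enumerate}[(a)]
\item If $\phi(0)=0$ or $(p,q)\neq(k,k)$, then $\Theta_\sigma(\xi\otimes\phi)$ is independent of $b$, and $\Theta_\sigma(g\xi\otimes g\phi)=g\Theta_\sigma(\xi\otimes\phi)$ for $g\in G$.
\item The map $\Theta_\sigma$ vanishes on $\MMM(V)\otimes\SSS^0(V)$ if and only if $\sigma\in D^{k+1}\fg$.
\end{enumerate}
Consequently, pairing with $T(V)$ defines a surjection
\begin{equation}
\theta:\bigl(\MMM(V)\otimes\SSS^0(V)\otimes T(V)\bigr)_G\to\gr^D_k\Lie^\vee(E).
\label{eqn:theta}
\end{equation}
\end{thm}
\begin{proof}
(a) We have $\Theta^{b'}_\sigma-\Theta^b_\sigma=\lambda_{\xi\otimes\phi}(c)$, where $c=c_\sigma(b,b')$. By (\ref{eqn:local}), $c=0$ if $p\neq q$, and $c\in D^{k+1}$ if $p=q>k$. If $p=q=k$, then $\lambda_{\xi\otimes\phi}(c)$ is a multiple of $\phi(0)$. This proves independence. Equivariance follows by functoriality for the isomorphism $g:V_\RR/L\to V_\RR/gL$.

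(b) Suppose $\sigma\in D^{k+1}\fg$. If $(p,q)\neq(1,1)$, then $\ol\sigma=0$ by Lemma~\ref{lma:depth}. If $(p,q)=(1,1)$, then $k=1$. After scaling, $\phi$ is a function on some $S$. On $\fp_S$ the derivation $\ol\sigma$ agrees on $K_\CC$ with a multiple of $\ad e_0$, which contributes nothing when $\phi(0)=0$.

Conversely, suppose $\Theta_\sigma$ vanishes on $\MMM(V)\otimes\SSS^0(V)$, and fix $S$. Let $U\subset E^k$ be defined by $x_i\notin S$ and $x_i-x_j\notin S$. Apply (P3) to the diagonal. We get a map $\iota:\fp_S\to\fp(U)$ that intertwines $\sigma_{b_0}$ with $\sigma_b$, where $b$ is local by transitivity. It sends $h$ to $(h,\dots,h)$. Modulo $D^2$ it sends $e_s$ to $\sum_ie_{\{x_i=s\}}$, as one sees by composing with the maps $x_i$ and $x_i-x_j$.

For $\mathbf s\in S^k$, let $\one_{\mathbf s}$ be the indicator function of $\mathbf s\in K^k/L_0^k$. By (\ref{eqn:leading}), the map $\lambda_{\Cor\otimes\one_{\mathbf s}}\circ\iota$ extracts the component in $R(K)e_{s_1}\otimes\dots\otimes R(K)e_{s_k}$. So this component of $\ol\sigma(h)\in\gr^k\fp_S$ equals $-\iota(h)\,\Theta^b_\sigma(\Cor\otimes\one_{\mathbf s})$. It vanishes for $\mathbf s\neq0$.

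It remains to treat $\mathbf s=0$. Suppose $(p,q)\neq(k,k)$. Then $\Theta_\sigma(\Cor\otimes\phi)$ depends only on $\phi(0)$, and equivariance under the scalar $2$ shows that it is zero. Suppose $(p,q)=(k,k)$. Then $\ol\sigma(h)$ is a constant multiple of the symmetric tensor $h\cdot e_0^{\otimes k}$. For $k\geq2$ it vanishes, because it is also a Lie polynomial. For $k=1$ it is removed by subtracting a multiple of $\ad e_0$. Thus $\sigma\in D^{k+1}\fg$.

By Lemma~\ref{lma:depth}(a), no other types occur in $D^k\fg/D^{k+1}\fg$. So (\ref{eqn:theta}) is well defined and surjective.
\end{proof}

\subsection{Coproduct}
Cut a frame into two words, and let $W,W'$ be the intersections of the hyperplanes in each. Then $V=V/W\oplus V/W'$, so $\SSS(V)=\SSS(V/W)\otimes\SSS(V/W')$, and likewise for $R$. The holonomy relations are homogeneous for the grading of words by the intersection of their hyperplanes. Hence deconcatenation defines a coproduct $\Delta$ on
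\[\bigoplus_{W\subsetneq V}\III(V/W)\otimes\SSS(V/W).\]

\begin{lma}
\label{lma:coproduct}
Let $\sigma\in D^i\fg$ and $\tau\in D^j\fg$ have types at least $(i,i)$ and $(j,j)$, where $i+j=k$. For $s\in\III(V)\otimes\SSS(V)$ and general $u\in V$,
\[\Theta^u_{[\sigma,\tau]}(s)=(\Theta^u_\sigma\otimes\Theta^u_\tau-\Theta^u_\tau\otimes\Theta^u_\sigma)(\Delta s).\]
On the right, each quotient $V/W$ is given the image of $u$ as its tangent vector.
\end{lma}
\begin{proof}
Choose a finite-dimensional subcoalgebra $Q=\bigoplus Q_W$ containing $s$. Then
\[\fq=\bigoplus_W\Hom(Q_W,R(V/W))\]
is an associative algebra under convolution, and multiplication by $h\in V_\CC$ is a derivation of it. Take $U$ small enough. By Lemma~\ref{lma:descent}, applied to the quotients $V/W$, the maps $\lambda$ combine into a Lie homomorphism $\lambda:\gr\,\fp(U)\to V_\CC\ltimes\fq$. The correlators $\Theta_\sigma^u$ on the quotients of dimension $i$ form an element of $\fq$. Put
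\[\epsilon(z)=\lambda(\ol\sigma z)-[\Theta^u_\sigma,\lambda z].\]
This is a derivation along $\lambda$. It kills $V_\CC$ by (\ref{eqn:Theta}), so it is $R(V)$-linear.

Hence $\epsilon(e_Y)$ is killed by $(H_Y)_\CC$. Its components have $\dim V/W=i+1\geq2$, so $H_Y$ has nonzero image in each such $V/W$. Thus $\epsilon(e_Y)=0$, and $\epsilon=0$. The same holds for $\tau$. Therefore $\lambda([\ol\sigma,\ol\tau]h)=[[\Theta^u_\sigma,\Theta^u_\tau],h]$, which is the assertion.
\end{proof}

\subsection{Admissible correlators}
Call an element $\sum F\otimes\phi_F$ of $\III(V)\otimes\SSS(V)$ \emph{admissible} if each $\phi_F$ vanishes on $H_f$ for every hyperplane $H$ of $F$. Let $\III^\adm(V)$ be the space of these elements. Let $\MM(V)$ be its image in $\MMM(V)\otimes\SSS^0(V)$.

\begin{lma}
\label{lma:admissible}
The map $(\MM(V)\otimes T(V))_G\to(\MMM(V)\otimes\SSS^0(V)\otimes T(V))_G$ is surjective.
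\end{lma}
\begin{proof}
Let $\Phi$ be a $G$-invariant linear form on $\MMM(V)\otimes\SSS^0(V)\otimes T_{a,b}$ that kills the admissible elements. View $\Phi(\xi)$ as a $T_{a,b}^*$-valued distribution on $V_f-\{0\}$. Consider the statement:
\begin{quote}
$(\ast_j)$ Each $\Phi(\xi)$ is supported on a finite union of sets $W_f$ with $\dim W\leq j$.
\end{quote}
By hypothesis $(\ast_{k-1})$ holds, and $(\ast_0)$ says that $\Phi=0$. We assume $(\ast_j)$ for some $1\leq j<k$ and deduce $(\ast_{j-1})$.

\emph{Step 1: $\Phi(\xi)$ is supported on the $j$-dimensional flats of the frames of $\xi$.} Let $v\in V_f$ lie outside these flats. For each frame $[l_1|\cdots|l_k]$ of $\xi$, at least $j+1$ of the adeles $l_i(v)$ are nonzero. So for a subspace $W'\subset K^k$ of dimension at most $j$, the condition $(t_il_i(v))_i\in W'_f$ defines a proper subspace of vectors $t\in K^k$. Apply this to the finitely many $W'$ that support $\Phi$ of the standard correlator symbol on $K^k$, with $t_i=1/l_i(y)$. By $G$-invariance, for general $y$ the point $v$ lies outside the support of every term in Lemma~\ref{lma:expansion}.

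\emph{Step 2: localization along a subspace.} Fix $W$ of dimension $j$. Take the distributions supported on finite unions of subspaces of dimension at most $j$. Let $X$ be their quotient by those for which $W$ can be omitted from the union. The pointwise stabilizer $G_W$ of $W$ acts trivially on $X$.

Let $\xi_W$ be the part of $\xi$ made of the frames that have $W$ as a flat, and let $Q=\{\xi_W:\xi\in\III(V)\}$. By Step 1, $\Phi$ induces a $G_W$-equivariant map
\[\Phi_W:Q\to\Hom(T_{a,b},X).\]
To prove $(\ast_{j-1})$, it suffices to show that $\Phi_W=0$ for every $W$.

Choose a complement $W'$ to $W$. Call a frame \emph{split} if each of its hyperplanes contains $W$ or $W'$. We can write $\xi_W=\sum_rn(A_r)z_r$, where the $z_r$ are combinations of split frames and $n(A)$ is the unipotent element given by $A\in\Hom(W',W)$. For integers $m\geq0$ put
\[q(m)=\sum_rn(mA_r)z_r.\]
For $m\geq1$ we have $q(m)=g_m\xi_W\in Q$, where $g_m\in G_W$ acts on $W'$ by $m^{-1}$.

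\emph{Step 3: $q(0)$ is a symbol that vanishes in $\MMM(V)$.} The split hyperplanes are the $H\supset W$ and the $H_1\oplus W'$, where $H_1$ is a hyperplane of $W$. On words with $k-j$ letters of the first kind and $j$ of the second, $q(0)$ is the pullback of $\xi$ under the substitution
\[e_H\mapsto e_H,\qquad e_{H_1\oplus W'}\mapsto t_{H_1}-t_W.\]
On all other words it is zero. Since $t_Z$ commutes with $e_H$ whenever $Z\subset H$, the substitution respects the holonomy relations of the split arrangement. So $q(0)$ is a symbol. In the split arrangement the two kinds of generators commute, so $q(0)$ kills Lie polynomials. In particular $q(0)\in Q$ and $\Phi_W(q(0))=0$.

\emph{Step 4.} Let $\mathsf t$ be the shift $m\mapsto m+1$. The operator $\prod_r(\mathsf t-n(A_r))$ kills the sequence $q(m)$, hence also $\Phi_W(q(m))$. The $n(A_r)$ commute and act unipotently on $\Hom(T_{a,b},X)$. So a power of $\mathsf t-1$ kills $\Phi_W(q(m))$, which is therefore a polynomial in $m\geq0$. For $m\geq1$ it equals $g_m\Phi_W(\xi_W)$, which is a polynomial in $m^{-1}$. It is thus constant, and it is zero by Step 3.
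\end{proof}

\subsection{Depth one}
Put $\EEE_{a,b}=(\SSS^0(K)\otimes T_{a,b}(K))_{K^\times}$ and $\EEE=\bigoplus\EEE_{a,b}$. The group $\Af^\times$ acts smoothly on $\EEE_{a,b}$ through $\SSS^0(K)$, and $\Af^\times/K^\times$ is compact. Hence $\EEE_{a,b}=\bigoplus_{\chi\in\fX_{a,b}}\EEE_\chi$.

For $\phi\in\SSS(V)$ and $l\in V^*$, define $\widehat\phi(l)$ by the Fourier expansion on $V_\RR$
\[\sum_{v\in V}\phi(v)\delta_v=\sum_{l\in V^*}\widehat\phi(l)\,e^{2\pi i\operatorname{Tr}l(z)}\,\mathrm{vol}.\]
The function $\widehat\phi$ is periodic and supported on a lattice. Its mean is proportional to $\phi(0)$. For $\phi\in\SSS^0(K)$ we have the Kronecker--Eisenstein series
\begin{equation}
\mathsf K_{a,b}(\phi)=\sum_{c\in K^\times}\frac{\widehat\phi(c)}{c^{a+1}\,\ol c^{\,b+1}},
\label{eqn:kronecker}
\end{equation}
defined by analytic continuation if $a=b=0$. It is a linear form on $\EEE_{a,b}$. Its $\chi$-component is Tate's zeta integral. This integral converges absolutely if $a+b>0$, and it is a nonzero local distribution times $L(1,\chi^{\pm1})$ if $a=b=0$ and $\chi\neq1$. Hence
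\begin{equation}
\text{$\mathsf K_{a,b}$ is nonzero on $\EEE_\chi$ for every $\chi\in\fX_{a,b}$ with $\chi\neq1$.}
\label{eqn:nonvanishing}
\end{equation}

The quotient by $D^2$ of the fundamental Lie algebra of a once-punctured elliptic curve is the elliptic polylogarithm. Thus $\theta(\phi\otimes z^a\ol z^b)$ is, up to a nonzero constant, the $(a,b)$-component of the Beilinson--Levin class of $\phi$ in $\Ext^1_\RRR(\QQ,\Sym^{a+b}H_1(E)(1))\otimes\CC$. By \cite[\S\S1, 3]{BL}, its real period is a nonzero constant times $\mathsf K_{a,b}(\phi)$.

\begin{lma}
\label{lma:depth1}
The map $\theta:\EEE\to\gr^D_1\Lie^\vee(E)$ is an isomorphism. We have $\dim\EEE_\chi=1$ for $\chi\neq1$, and $\EEE_\chi\cong K^\times\otimes\CC$ for $\chi=1$.
\end{lma}
\begin{proof}
An eigendistribution of $\Af^\times$ on $\Af$ with a given character is unique up to a scalar \cite{W}. For the trivial character it is evaluation at $0$. Take the homology of $K^\times$ with coefficients in $0\to\SSS^0\to\SSS\to\CC\to0$, tensored with $T_{a,b}$. We find that $\dim\EEE_\chi\leq1$ for $\chi\neq1$. For $\chi=1$ we find that $\alpha\mapsto\one_{\alpha L_0}-\one_{L_0}$ maps $K^\times\otimes\CC$ onto $\EEE_\chi$.

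By functoriality $\Theta^u_\sigma(\one_{\alpha L_0})=\Theta^{u/\alpha}_\sigma(\one_{L_0})$. So (P2) gives $\theta(\one_{\alpha L_0}-\one_{L_0})=\pm\kappa_\alpha$. The Kummer map is injective on $K^\times\otimes\CC$. Together with (\ref{eqn:nonvanishing}), this gives the dimensions and shows that $\theta$ is injective on each $\EEE_\chi$.

It remains to see that $\ker\theta$ is stable under $\Af^\times$. An element $\tau\in\mathrm{Gal}(\ol\QQ/K)$ acts on $\RRR$ by an equivalence. Let $s\in\Af^\times$ have Artin symbol $\tau|_{K^{\rm ab}}$. By the main theorem of complex multiplication \cite[Theorem 5.4]{Sh}, there is an isomorphism $(\CC/L)^\tau\cong\CC/s^{-1}L$ under which $\tau$ acts on torsion points by $s^{-1}$. So conjugation by $\tau$ takes the Beilinson--Levin class of $\phi$ to that of $s^{-1}\phi$. It commutes with complex multiplication, and hence preserves the $(a,b)$-components.
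\end{proof}

\section{Modular complexes and homology of $\GL_k(K)$}
\label{sec:modular}

\subsection{Modular complexes}
Deconcatenation maps $\III^\adm(V)$ to the sum of the $\III^\adm(V_1)\otimes\III^\adm(V_2)$ over the decompositions $V=V_1\oplus V_2$. Its antisymmetrization descends to $\MM$. Extended by the Leibniz rule, it is the differential of the \emph{adelic modular complex}
\[\MM^n(V)=\bigoplus_{V=V_1\oplus\dots\oplus V_n}\MM(V_1)\wedge\dots\wedge\MM(V_n).\]
Here the decompositions are unordered, the $V_i$ are nonzero, and the blocks anticommute. The spaces $\LLL_k=(\MM(K^k)\otimes T(K^k))_{\GL_k(K)}$ form a graded Lie coalgebra $\LLL$ with $\LLL_1=\EEE$. By Shapiro's lemma,
\begin{equation}
(\MM^\bullet(V)\otimes T(V))_G=\CE^\bullet(\LLL)_k.
\label{eqn:shapiro}
\end{equation}

For $v\in V_f-\{0\}$, let $\Omega^\bullet_v$ be the algebra of differential forms generated by the $d\log l$ with $l\in V^*$ and $l(v)\neq0$. Put $\Omega^\bullet_0=0$. Let $\KKK_j$ be the space of locally constant compactly supported functions $s$ on $V_f$, with values in $j$-forms, such that $s(v)\in\Omega^j_v$ for all $v$. Thus
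\[\KKK_0=\SSS^0(V),\qquad\KKK_1=\bigoplus_H\{\phi\in\SSS(V):\phi|_{H_f}=0\}.\]
We call $N(V)=\KKK_k$ the \emph{adelic Steinberg module}. Let $B_r$ be the sum of the $N(V_1)\otimes\dots\otimes N(V_r)$ over the ordered decompositions of $V$ into $r$ nonzero summands.

\begin{lma}
\label{lma:resolutions}
There are exact sequences of $G$-modules
\begin{gather}
0\to N(V)=\KKK_k\to\KKK_{k-1}\to\dots\to\KKK_0\to0,\label{eqn:koszul}\\
0\to\III^\adm(V)\to B_k\to B_{k-1}\to\dots\to B_1\to0.\label{eqn:bar}
\end{gather}
\end{lma}
\begin{proof}
All terms are spaces of compactly supported sections of sheaves on the totally disconnected space $V_f$. So we may check exactness on the stalk at a point $v\neq0$. The differential in (\ref{eqn:koszul}) is contraction with the Euler vector field. Multiplication by any $d\log l\in\Omega^1_v$ is a contracting homotopy.

The algebra $\Omega_v$ is a union of Orlik--Solomon algebras, so it is graded by the span of the linear forms involved \cite{OT}. Take the part of its reduced bar complex that has internal degree $k$ and span $V^*$. This is the stalk of $B_\bullet$, and its top cycles form the stalk of $\III^\adm(V)$. It therefore suffices to show that $\Omega_v$ is Koszul.

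The Orlik--Solomon algebra of a supersolvable arrangement is Koszul \cite{SY}. So we only need to enlarge a finite set $\mathcal H$ of hyperplanes avoiding $v$ to a supersolvable set avoiding $v$. We use induction on $k$; the case $k=1$ is trivial. For general $y\in V$, no member of $\mathcal H$ contains $y$, and the hyperplanes $(H\cap H')+Ky$ with $H\neq H'$ in $\mathcal H$ avoid $v$. These hyperplanes come from $V/Ky$. Enlarge them to a supersolvable set there, and add its pullback to $\mathcal H$. The result is of fiber type, hence supersolvable.
\end{proof}

\subsection{Homology in low degree}
\subsubsection{Automorphic forms}
Let $G_f=\GL(V_f)$. Let $M$ be an irreducible algebraic representation of $\GL_k\times\GL_k$, on which $G$ acts through $g\mapsto(g,\ol g)$. Let $\AAA(M)$ be the de Rham complex, with coefficients in $M^*$, of the tower of locally symmetric spaces of $G$. For $k=2$ these are the Bianchi threefolds. For every smooth $G_f$-module $\Sigma$,
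\begin{equation}
H_n(G,\Sigma\otimes M)^*=\Ext^n_{G_f}(\Sigma,\AAA(M)).
\label{eqn:ext}
\end{equation}
Indeed, this is de Rham's theorem if $\Sigma$ is compactly induced from the trivial representation of an open compact subgroup, and any $\Sigma$ has a resolution by sums of such modules.

We use three published results.
\begin{enumerate}
\item[(A1)] (Franke \cite[Theorems 14, 18, 19]{F}; see also \cite[III.3.3]{BW}.) In the derived category of smooth $G_f$-modules, $\AAA(M)$ has a finite filtration. The degree-$n$ cohomology of its associated graded is a direct summand of
\[\bigoplus_{(P,\pi)}\Ind_{P_f}^{G_f}\pi_f\otimes H^{n-\ell(w)}(\mathfrak m_P,K_P;\pi_\infty\otimes M_w).\]
Here $P$ is a standard parabolic subgroup, and induction is normalized. The representation $\pi$ is a twist of a discrete automorphic representation of the Levi factor, with real exponent in the closed positive chamber modulo the center of $G$. The module $M_w\subset H^{\ell(w)}(\fn_P,M^*)$ is the Kostant constituent whose infinitesimal character is dual to that of $\pi_\infty\delta_P^{1/2}$; if there is none, the term is absent. The last factor is the relative Lie algebra cohomology of the Levi factor modulo its split center. The sum is admissible, so it is also a product of smooth modules.
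\item[(A2)] (Jacquet--Shalika \cite{JS}.) The cuspidal support of an automorphic representation of $\GL_k$ is determined by almost all of its Satake parameters.
\item[(A3)] (M\oe glin--Waldspurger \cite{MW}.) A discrete representation of $\GL_n$ whose cuspidal support consists of Hecke characters is a character $\eta\circ\det$. It has multiplicity one, and its support is the segment $\eta|\cdot|^{(n-1)/2},\dots,\eta|\cdot|^{(1-n)/2}$.
\end{enumerate}

Part (a) of the next lemma is known \cite{BFG}. In part (b), $\Af^\times$ acts through $\SSS^0(V)$.

\begin{lma}
\label{lma:automorphic}
\begin{enumerate}[(a)]
\item If $M$ is nontrivial, then $H_*(G,M)=0$.
\item Let $k\geq2$. Then $H_n(G,\SSS^0(V)\otimes T_{a,b})=0$ for $n<2k-2$. For $n=2k-2$ it is a direct sum of characters $\chi\in\fX_{a,b}$, each with multiplicity at most one.
\end{enumerate}
\end{lma}
\begin{proof}
By (\ref{eqn:ext}), a pair $(P,\pi)$ contributes only if $\Ext^*_{G_f}(\Sigma,\Ind\pi_f)\neq0$. Put $\vartheta=\pi_f\delta_P^{1/2}$.

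(a) Take $\Sigma=\CC$. If $P\neq G$, then $\vartheta$ is strictly dominant, so it is nontrivial on the center of the Levi factor. By Frobenius reciprocity the pair does not contribute. If $P=G$, the Bernstein center shows that $\pi$ has the Satake parameters of the trivial representation. By (A2) and (A3), $\pi$ is trivial, and then so is $M$.

(b) Take $\Sigma=\SSS^0(V)$. Let $(P,\pi)$ contribute, and let $\chi\in\fX_{a,b}$ be its character on the center of $G$. Then $|\chi|=|\cdot|^{-(a+b)/2}$.

At a finite place $\wp$, let $V_\wp$ be the completion of $V$. The module $C_c^\infty(V_\wp)$ is an extension of $\CC$ by $C_c^\infty(V_\wp-\{0\})$. The latter is induced, without normalization, from the module $C_c^\infty(K_\wp^\times)$ of the stabilizer of a line. So the cuspidal support of each constituent of $C_c^\infty(V_\wp)$ contains
\begin{equation}
|\cdot|^{(k-1)/2},\ |\cdot|^{(k-3)/2},\ \dots,\ |\cdot|^{(3-k)/2}.
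\label{eqn:segment}
\end{equation}
Such supports form a closed subset of the Bernstein variety. A central element vanishing on this subset kills both pieces, so it acts nilpotently on $\SSS^0(V)$. Hence the local supports of $\Ind\pi_f$ contain (\ref{eqn:segment}). By (A2), the cuspidal support of $\pi$ consists of (\ref{eqn:segment}) and
\[\nu=\chi|\cdot|^{(1-k)/2}.\]

List these $k$ characters in the order given, with $\nu$ last. Their components at infinity are $z^{p_i}\ol z^{q_i}$, and both $p_i$ and $q_i$ decrease by at least $1$ at each step. By (A3), $\pi$ is a character whose blocks are intervals of this list. By dominance, the blocks come in the same order. Thus the infinitesimal character of $\pi_\infty$ is dominant and regular. It follows that $w$ is the longest Kostant representative, and $\ell(w)=\dim_\RR\fn_P$.

Suppose $P=G$. Then $\pi$ is trivial. We claim that the smooth homology $H_*(G_f,\SSS^0(V))$ vanishes, so that there is no contribution. Evaluate at $0$ at one place after another. This gives an exhaustive filtration of $\SSS^0(V)$ whose graded pieces each have a tensor factor $C_c^\infty(V_\wp-\{0\})$. By Shapiro's lemma, the homology of $\GL(V_\wp)$ in this factor is the homology of the stabilizer of a line in $C_c^\infty(K_\wp^\times)\otimes\delta^{-1}$. The center of the Levi factor $\GL_{k-1}$ acts on this module by a nontrivial character. The claim follows.

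Suppose $P\neq G$. Then $\dim_\RR\fn_P\geq2k-2$, which proves the vanishing. In degree $2k-2$, the group $P$ is the stabilizer of a line or a hyperplane $W$, and it contributes at most
\[\Hom_{P_f}(\SSS^0(V),\vartheta)=\Hom_{P_f}(\SSS(V),\vartheta).\]
The equality holds because $\vartheta\neq1$. The exponent of $\vartheta$ on $\GL(V/W)$ is negative. So no nonzero local $\vartheta$-eigendistribution is supported on $W_\wp$. Since $V_\wp-W_\wp$ is a single orbit, the displayed space has dimension at most one.

If $\dim V/W\geq2$, the stabilizer of a point of that orbit maps onto the abelianization of $P$. Then the only possible eigencharacter is that of Haar measure, namely $|\det|$, which differs from $\vartheta$. So $W$ is a hyperplane, and $\chi$ determines the pair $(P,\pi)$.
\end{proof}

\subsubsection{An Eisenstein class}
We now show that the homology in degree $2k-2$ comes from the stabilizer of a hyperplane. As usual in Eisenstein cohomology \cite{H}, we compute a constant term.

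\begin{lma}
\label{lma:eisenstein}
For $k\geq2$, the map $H_{2k-2}(G,\KKK_1\otimes T_{a,b})\to H_{2k-2}(G,\KKK_0\otimes T_{a,b})$ is surjective.
\end{lma}
\begin{proof}
Let $\mathfrak H$ be the contractible space of positive Hermitian forms on $V_\RR$. For a nonzero complex linear form $l$, let $p_l:\mathfrak H\to\{l=1\}$ send a Hermitian form to the point of $\{l=1\}$ orthogonal to $\ker l$. For $f\in T_{a,b}$ put
\[\eta_l(f)=p_l^*\Bigl(f\,\frac{\mathrm{vol}}{dl\wedge d\ol l}\Bigr).\]
This $(2k-2)$-form is closed, since it is the pullback of a form of top degree. It is homogeneous in $l$ of bidegree $(-a-k,-b-k)$. For $\phi\in\SSS^0(V)$ put
\[\Eis(\phi\otimes f)=\lim_{\varepsilon\to0}\sum_{l\in V^*-\{0\}}\widehat\phi(l)\,\rho(\varepsilon l)\,\eta_l(f),\]
where $\rho$ is smooth, compactly supported, and equal to $1$ near $0$.

If $a+b>0$, the sum converges absolutely without the cutoff. In general $\widehat\phi$ is periodic of mean zero, so one summation by parts makes it absolutely convergent. Hence the limit exists locally uniformly with all derivatives, also for smooth families of cutoffs, and it does not depend on $\rho$. So $\Eis$ is a $G$-equivariant map to closed forms on $\mathfrak H$. It defines a linear form on $H_{2k-2}(G,\KKK_0\otimes T_{a,b})$.

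Fix $H=\ker l_0$, and let $\fn=\Hom(V/H,H)\subset G$. The polynomial $f=l_0^a\ol l_0^{\,b}$ is $\fn$-invariant. Let $\phi$ vanish on $H_f$, and let $\Lambda\subset\fn$ be a lattice fixing $\phi$. Define
\[z(\phi)=\mathrm{vol}(\fn_\RR/\Lambda)^{-1}\,[\Lambda]\otimes\phi\otimes f,\]
where $[\Lambda]\in H_{2k-2}(\Lambda)$ is the fundamental class. This class comes from $\KKK_1$. Its image in the homology of $G$ is independent of $\Lambda$, and $z$ commutes with $\Af^\times$.

The value of $\Eis$ on $z(\phi)$ is a mean over the torus $\fn_\RR/\Lambda$. By equivariance, the restriction of $\rho(\varepsilon l\circ n)\eta_l(f)$ to an $\fn_\RR$-orbit has the form $\kappa_\varepsilon(l\circ n)\,dn$ for a function $\kappa_\varepsilon$. Group the terms by cosets $l+Kl_0$. If $l\notin Kl_0$, then $\fn_\RR$ acts transitively on $l+\CC l_0$ by translations. The contribution of such a coset is therefore proportional to the mean of $\widehat\phi$ on it. This mean is a Fourier coefficient of $\phi|_H$, so it is zero.

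The map $p_{l_0}$ is an affine isomorphism from the orbit to $\{l_0=1\}$. So the coset $Kl_0$ contributes a nonzero constant times
\[\sum_{c\in K^\times}\frac{\widehat\phi(cl_0)}{c^{a+k}\,\ol c^{\,b+k}}.\]
This is a nonzero multiple of $\mathsf K_{a+k-1,b+k-1}(\phi')$, where $\phi'\in\SSS^0(K)$ is the integral of $\phi$ along the fibers of $l_0$. The map $\phi\mapsto\phi'$ is surjective, and it twists the action of $\Af^\times$ by $|\cdot|^{k-1}$. By (\ref{eqn:nonvanishing}), the image of $z$ has a nonzero $\chi$-component for every $\chi\in\fX_{a,b}$. Lemma~\ref{lma:automorphic}(b) completes the proof.
\end{proof}

\subsubsection{Parabolic subgroups}
\begin{lma}
\label{lma:parabolic}
Let $1\leq j<k$ and $d=k-j$. Then
\[H_n(G,\KKK_j\otimes T_{a,b})\cong\bigoplus_{r\geq0}H_r(\GL_d(K))\otimes H_{n-2d-r}\bigl(\GL_j(K),N(K^j)\otimes T_{a+d,b+d}\bigr).\]
\end{lma}
\begin{proof}
Write $V=W\oplus V'$ with $\dim W=d$. The stabilizer $P$ of $W$ has unipotent radical $\fn=\Hom(V',W)$. The grading of $\Omega_v$ by spans shows that $\KKK_j$ is induced from the $P$-module $N(V')\otimes\SSS(W)$. On the fiber over $v'\in V'_f$, an element $A\in\fn$ acts by the translation $Av'$.

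Let $J$ be the module of $\fn$-coinvariants of $N(V')\otimes\SSS(W)$. The action of $\fn$ on $N(V')\otimes\SSS(W)$ extends to a smooth action of $\fn_f$, while its action on $T_{a,b}$ is unipotent. Hence
\[H_n(\fn,N(V')\otimes\SSS(W)\otimes T_{a,b})=J\otimes H_n(\fn_\CC,T_{a,b}),\]
with Lie algebra homology on the right. Let $T'$ be an irreducible constituent of $H_n(\fn_\CC,T_{a,b})$ for the Levi factor. A scalar $c\in\GL(W)$ acts on $T'$ with complex absolute value $|c|^m$ for some $m$. A scalar $c\in\GL(V')$ then acts with absolute value $|c|^{-m-a-b}$.

We claim that integration over $W_f$,
\begin{equation}
J\to N(V')\otimes|{\det}_W|_f,
\label{eqn:integration}
\end{equation}
tensored with $T'$, induces an isomorphism on the homology of $\GL(W)\times\GL(V')$. For each finite place $\wp$, let $\varpi_\wp\in K^\times$ generate a positive power of $\wp$. We use the fact that homology vanishes when $c-1$ is invertible on the coefficients for some central element $c$.

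Suppose $m\neq2d$. View both sides of (\ref{eqn:integration}) as sheaves on $V'_f-\{0\}$. The homology of $\GL(W)$ may be computed on stalks. At a point $v'$, choose $\wp$ with $v'_\wp\neq0$. In the stalk, the variable in $W_\wp$ has already been integrated out. The scalar $\varpi_\wp\in\GL(W)$ is a unit at all other places. So it acts on the stalk as $|\varpi_\wp|^{-2d}$ times an operator of locally finite order. After tensoring with $T'$, the operator $\varpi_\wp-1$ is invertible, and the homology of both sides vanishes.

Suppose $m=2d$. Enumerate the places, and let $J_i$ be obtained from $J$ by integrating over $W_\wp$ at the first $i$ places. The target of (\ref{eqn:integration}) is $\varinjlim J_i$. If $\wp$ is the $i$-th place, the kernel of the surjection $J_{i-1}\to J_i$ is supported on $\{v'_\wp=0\}$. So the scalar $\varpi_\wp\in\GL(V')$ acts on this kernel with locally finite order. Since $m+a+b>0$, the kernel tensored with $T'$ has no homology. This proves the claim.

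On $\GL(W)$ we have $|\det|_f=(\det\cdot\ol{\det})^{-1}$. By Lemma~\ref{lma:automorphic}(a), only those $T'$ contribute on which $\GL(W)$ acts by $\det\cdot\ol{\det}$. Apply Kostant's theorem \cite[III.3.1]{BW} to the holomorphic factor $\Sym^aV^*$. The constituents of its $\fn$-homology correspond to the $d$-element subsets of
\[(a+k-1,\ k-2,\ \dots,\ 1,\ 0).\]
The group $\GL(W)$ acts by $\det$ only for the subset $(k-2,\dots,j-1)$. That constituent lies in degree $d$ and equals $\det_W\otimes\Sym^{a+d}V'^*$. The antiholomorphic factor is treated in the same way. So exactly one $T'$ contributes, and it lies in degree $2d$. The Hochschild--Serre spectral sequence and the K\"unneth formula give the result.
\end{proof}

\subsubsection{The vanishing theorem}
\begin{thm}
\label{thm:vanishing}
For $k\geq2$ and $i<k$, we have $H_i(G,N(V)\otimes T(V))=0$.
\end{thm}
\begin{proof}
We use induction on $k$. By (\ref{eqn:koszul}), there is a spectral sequence
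\[E^1_{j,n}=H_n(G,\KKK_j\otimes T_{a,b})\]
that converges to zero. No differential enters the column $j=k$. The differentials leaving $E_{k,i}$ land in total degree $k+i-1\leq2k-2$.

For $2\leq j<k$, Lemma~\ref{lma:parabolic} and the induction hypothesis give $E^1_{j,n}=0$ for $n<2(k-j)+j$, that is, in total degree less than $2k$. For $j=1$, the same lemma gives vanishing in total degree less than $2k-1$. For $j=0$, Lemma~\ref{lma:automorphic} gives vanishing in degree less than $2k-2$, and Lemma~\ref{lma:eisenstein} gives $E^2_{0,2k-2}=0$. The differential from column $k$ to column $0$ occurs on page $k\geq2$. So all differentials leaving $E_{k,i}$ vanish, and $E^1_{k,i}=0$.
\end{proof}

\subsection{Relating the modular complexes to the Galois Lie coalgebra}
\label{sec:relating}

\begin{thm}
\label{thm:cofree}
The Lie coalgebra $\LLL$ is the cofree conilpotent Lie coalgebra on $\EEE$.
\end{thm}
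\begin{proof}
Let $k\geq2$ and write $T=T(V)$. Consider a decomposition of $V$ into $r<k$ summands, of dimensions $k_i$. By Theorem~\ref{thm:vanishing} and the K\"unneth formula, its contribution to $H_*(G,B_r\otimes T)$ begins in degree at least $\sum_{k_i\geq2}k_i\geq k-r+1$.

Let $Z_r\subset B_r$ be the cycles in (\ref{eqn:bar}). We have $Z_1=B_1$ and exact sequences $0\to Z_r\to B_r\to Z_{r-1}\to0$. Induction on $r$ gives $H_n(G,Z_r\otimes T)=0$ for $r<k$ and $n\leq k-r$. Taking $r=k-1$, we obtain an isomorphism
\[(\III^\adm(V)\otimes T)_G\xrightarrow{\ \sim\ }(B_k\otimes T)_G=\EEE^{\otimes k}.\]
It respects deconcatenation.

The canonical projection of an enveloping algebra onto its Lie algebra is functorial. On words of length $k$ it is given by an element of $\QQ[S_k]$, the first Eulerian idempotent. Its transpose therefore preserves $\III(V)$ and $\III^\adm(V)$, and it commutes with the isomorphism above. The kernel of the transpose consists of the forms that vanish on Lie polynomials. Dividing both sides by this kernel identifies $\LLL_k$ with the degree-$k$ part of the cofree Lie coalgebra on $\EEE$, compatibly with the cobracket.
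\end{proof}

\begin{proof}[Proof of Theorems A and B]
By Theorem~\ref{thm:correlators} and Lemma~\ref{lma:admissible}, the map
\[\theta:\LLL\to\gr^D\Lie^\vee(E)\]
is surjective. By Lemma~\ref{lma:coproduct}, it is a morphism of Lie coalgebras. Suppose its kernel is nonzero, and take a nonzero element of least degree in it. The cobracket of this element vanishes. By Theorem~\ref{thm:cofree} it has degree $1$, which contradicts Lemma~\ref{lma:depth1}. So $\theta$ is an isomorphism. The cochain complex of a cofree Lie coalgebra is acyclic in each depth $k\geq2$. In view of (\ref{eqn:shapiro}), this proves Theorem~A.

Dually, $\gr_D\fg_E$ is the free pronilpotent Lie algebra on the dual of $\EEE$. Choose a continuous graded section of $\fg_E\to\gr^1_D\fg_E$. It induces a map from this free Lie algebra to $\fg_E$. This map takes the lower central series to the depth filtration, and it is an isomorphism on the associated graded. Both filtrations are finite in each type, by Lemma~\ref{lma:depth}(a). So it is an isomorphism of filtered Lie algebras. Lemma~\ref{lma:depth1} lists the generators.
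\end{proof}

\subsubsection*{Remark}
It follows that the map (\ref{eqn:theta}) is also an isomorphism. Thus every relation among the correlators of depth $k$ follows from linearity in the symbol and invariance under $\GL_k(K)$.

\section{Applications}
\label{sec:applications}

\subsection{Bianchi complexes for every imaginary quadratic field}
Let $\OOO$ be the ring of integers of $K$ and $V=K^2$. Let $\mathbf B^\bullet$ be the complex of the Bianchi (Voronoi) tessellation of $\HH^3$, with the polyhedra, faces and edges in degrees $0,1,2$. The complex
\[\mathbf B^\bullet_\infty=\bigl(\mathbf B^\bullet\otimes\SSS^0(V)\otimes T(V)\bigr)_{\GL_2(\OOO)}\]
is a direct limit of sums of chain complexes of orbifolds $\Gamma\backslash\HH^3$ with coefficients in $T(V)$. Here $\Gamma$ runs over the stabilizers of nonzero torsion points, which include the groups $\Gamma_1(\mathfrak a)$. Write $\gr_1=\gr^D_1\Lie^\vee(E)$, and identify $K^\times\otimes\CC$ with its image in $\gr_1$.

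\begin{cly}
For every $K$, the map $\theta$ induces a surjective morphism of complexes
\[\mathbf B^\bullet_\infty\to\CE^\bullet\bigl(\gr^D\Lie^\vee(E)\bigr)_{D=2}\big/\bigl(K^\times\wedge\gr_1\bigr).\]
In particular, the correlators on the faces of each polyhedron sum to zero in $\gr^D_2\Lie^\vee(E)$.
\end{cly}
\begin{proof}
The space $\MMM(V)$ is the space of $1$-cycles of the complete graph on $\PP^1(K)$. Send a face to its boundary cycle and apply (\ref{eqn:theta}). The boundary of a polyhedron goes to zero.

To treat edges, extend $\theta$ to $\SSS(K)\otimes T(K)$. For nonconstant polynomials use Theorem~\ref{thm:correlators}(a), and send $\one_{L_0}\otimes1$ to zero. The extension is $K^\times$-invariant modulo Kummer classes. An edge is a frame up to order, so it splits a coefficient into a sum of products $\psi_1\otimes\psi_2$. Send it to $\sum\theta(\psi_1)\wedge\theta(\psi_2)$.

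Modulo Kummer classes, $\Theta^u(\psi)$ differs from $\theta(\psi)$ by $\psi(0)$ times a fixed linear form on $\fg$. On a cycle these corrections cancel, because each vertex is entered as often as it is left. So Lemma~\ref{lma:coproduct} shows that we have a morphism of complexes.

The sides of the triangle $(0,1,\infty)$ are edges of the tessellation, and together they bound a $2$-chain. By Lemma~\ref{lma:expansion}, this triangle generates $\MMM(V)$ under $\GL_2(K)$. Surjectivity follows from Theorem~\ref{thm:correlators}.
\end{proof}

\subsection{Finite level}
\begin{cly}
\label{cly:finite}
Suppose that $K$ has class number one and $L_0=\OOO$. Let $S=E[\mathfrak a]$ for any nonzero ideal $\mathfrak a$. Then $D^2\fg_S=[\fg_S,\fg_S]$. Hence $\fg_S$ is generated by any lifts of its depth-$1$ part, and the depth-$2$ coboundary map of $\gr_D\fg_S$ is injective.
\end{cly}
\begin{proof}
The inclusion $[\fg_S,\fg_S]\subset D^2\fg_S$ follows from Lemma~\ref{lma:depth}(b). We must show that every element of $H^1(\fg_S)$ vanishes on $D^2\fg_S$. In type $(1,1)$ we have $D^2\fg_S=0$, by the proof of Lemma~\ref{lma:depth}(a). So fix $(a,b)\neq(0,0)$.

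By Theorem~B, $H^1(\fg_S)\subset H^1(\fg_E)=\EEE$. This subspace is spanned by extensions that belong to the Tannakian subcategory $\RRR_S\subset\RRR$ generated by the fundamental group of $E-S$. We may choose $v_0$ so that the discriminant of $(E,v_0)$ is $1$.

Let $s\equiv1\pmod{\mathfrak a}$ be a unit idele, and let $\tau$ extend its Artin symbol. The main theorem of complex multiplication identifies $E^\tau$ with $E$, fixing $S$ pointwise. It changes $v_0$ by a root of unity, which does not affect the unipotent fundamental group. So every tensor construction on the fundamental Lie algebra is identified with its $\tau$-conjugate. On $\gr^W$ this identification commutes with all morphisms, because the Hodge classes on powers of $E$ are generated by the polarization and complex multiplication. Subobjects and morphisms are determined by their associated graded. Hence conjugation by $\tau$ is isomorphic to the identity on $\RRR_S$.

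Thus $s$ fixes $H^1(\fg_S)$. So $H^1(\fg_S)\cap\EEE_{a,b}$ lies in the sum of the lines $\EEE_\chi$ for which the conductor $\mathfrak c$ of $\chi$ divides $\mathfrak a$. By Tate's local computation, such a line is spanned by the class of the $\chi$-eigenfunction of the unit ideles supported on the generators of $E[\mathfrak c]$. For $\mathfrak c=\OOO$ this is $\one_\OOO$, which is allowed by Theorem~\ref{thm:correlators}(a). These are functions on $S$, so their correlators vanish on $D^2\fg_S$ by (\ref{eqn:Theta}).
\end{proof}

\end{document}
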